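\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\codim}{codim}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\T}{{\mathbf T}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\Qbar}{\overline{\mathbf Q}}
\newcommand{\Qab}{{\mathbf Q}^{\mathrm{ab}}}
\newcommand{\h}{\hat h}
\newcommand{\Jnew}{J^{\mathrm{new}}}

\begin{document}
\title{A polynomial lower bound for heights on modular Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $N$ be a positive integer, and let $X$ be one of the modular curves $X_0(N)$, $X_1(N)$ over $\Q$. Assume that $X$ has genus $g\geq 1$, and let $J$ be its Jacobian. We write $\h$ for the absolute N\'eron--Tate height on $J(\Qbar)$ attached to twice the theta divisor. For $x\in J(\Qbar)$ put
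\[
\delta(x)=[\Qab(x):\Qab],
\]
where $\Qab$ is the maximal abelian extension of $\Q$. Thus $\delta(x)\leq[\Q(x):\Q]$.

The height vanishes exactly on the torsion points, and we ask how small it can be elsewhere. On a fixed abelian variety, Masser \cite{Mas} bounded it below by a negative power of the degree of the point, the exponent growing with the dimension. Bounds which are explicit in the dimension and the Faltings height are due to Bosser and Gaudron \cite{BG} and to Gaudron and R\'emond \cite{GR}. For $J$ these are exponentially small in $g$, even for rational points. Baker and Silverman \cite{BS} proved that there is a positive lower bound on the nontorsion points of $J(\Qab)$, but their constant is not explicit. For abelian varieties with complex multiplication there are much sharper results in the degree \cite{DH}, \cite{Car}, with constants depending on the variety.

We prove a bound which is polynomial in the genus and in the relative degree at the same time.

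\begin{thm}\label{thm:main}
There is an absolute, effectively computable constant $c>0$ such that, for every $N$ and every nontorsion point $x\in J(\Qbar)$,
\[
\h(x)\geq c\,g^{-12}\,\delta(x)^{-63}.
\]
\end{thm}

No attempt is made to optimize the exponents. If $X$ maps over $\Q$ onto a curve of genus at least $2$, the map has degree at most $g$. Pulling back gives the same bound, with $g^{-13}$ in place of $g^{-12}$, on the Jacobian of that curve. This applies in particular to the Atkin--Lehner quotients $X_0^*(N)$ of genus at least $2$.

The general methods lose an exponential factor because they use the integer multiples of $x$, and a zero estimate in dimension $g$ needs exponentially many points. Passing to the simple quotients of $J$ does not help. They may have large dimension, and the projections distort heights by congruence numbers. We use Hecke translates of $x$, exponentially many of which have height only polynomially larger than $\h(x)$. We work on a subquotient of $J$ whose polarization has degree at least $1$, and the cusp supplies integral tangent vectors of controlled length.

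In Section \ref{sec:small} we prove a height inequality for finite sets of points which are $\ell$-adically close to the origin of an abelian variety. In Section \ref{sec:hecke} we apply it to Hecke translates. In Section \ref{sec:red} we use reduction modulo $\ell$ to bring an arbitrary point close to the origin, which proves the theorem. Section \ref{sec:heegner} treats Heegner points.

\medskip

Our motivation is Mazur's question \cite{Maz} about the rational points of $X_0^*(p)$, which also led Baker and Hasegawa \cite{BH} to determine the automorphisms of this curve. We do not answer that question. Theorem \ref{thm:main} does give uniform information on the Mordell--Weil group in which those points lie, and on the $L$-values which govern it. Let $\mathcal F_p$ be the set of newforms $f$ of weight $2$ on $\Gamma_0(p)$ for which $L(f,s)$ has a simple zero at $s=1$.

\begin{cor}\label{cor:heegner}
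There are absolute constants $c,C>0$ with the following properties, for every prime $p$.
\begin{enumerate}
\item $\prod_{f\in\mathcal F_p}L'(f,1)\geq (c\,p^{-21})^{\#\mathcal F_p}$.
\item The Hecke module generated by the Heegner divisors has index at most $p^{Cp}$ in its saturation in $J_0(p)(\Q)/\mathrm{torsion}$.
\end{enumerate}
\end{cor}

Since $L'(f,1)\ll p$, the first part shows that the proportion of $f\in\mathcal F_p$ with $L'(f,1)<p^{-A}$ is $O(1/A)$, uniformly in $p$. If every form with odd functional equation lies in $\mathcal F_p$, then by \cite{KL} the saturation in the second part contains the image of the whole Mordell--Weil group of $X_0^*(p)$.

Throughout, the constants implied by $\ll$ and $\gg$ are absolute and effective.

\section{Points close to the origin}\label{sec:small}

Fix a prime $\ell\geq3$. Let $A$ be an abelian variety of dimension $r\geq1$ over a number field $K$, with good reduction above $\ell$. For a place $v$ put $n_v=[K_v:\Q_v]/[K:\Q]$. Absolute values extend the usual ones on $\Q$, and for $v\mid\ell$ the valuation is normalized by $v(\ell)=1$.

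For $v\mid\ell$ choose parameters $z_1,\dots,z_r$ on the formal group of $A$ at $v$. For $P\in A(K)$ define
\[
\nu_v(P)=\min\{1,v(z_1(P)),\dots,v(z_r(P))\}
\]
if $P$ reduces to the origin, and $\nu_v(P)=0$ otherwise. Put
\[
\nu(P)=\sum_{v\mid\ell}n_v\nu_v(P)\in[0,1].
\]
This number does not change when $K$ is enlarged. The points with $\nu_v\geq w$ form a group, and homomorphisms do not decrease $\nu_v$.

\begin{lem}\label{lem:torsion}
If $P$ is a torsion point and $\ell^k\nu(P)\geq1$, then $\ell^kP=0$.
\end{lem}

\begin{proof}
Multiplication by $\ell$ factors through Frobenius modulo $\ell$, so
\[
[\ell](z)=\ell z+\ell\cdot(\text{terms of degree}\geq2)+(\text{terms of degree}\geq\ell).
\]
Hence $\nu_v(\ell P)\geq\min\{1,\ell\nu_v(P)\}$, and $\nu_v(\ell^kP)=1$ for some $v$. As $\ell\geq3$, the same formula shows that the group $\{\nu_v=1\}$ has no $\ell$-torsion. It has no torsion prime to $\ell$ either.
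\end{proof}

Let $L$ be a symmetric ample line bundle on $A$, rigidified at the origin and equipped with its canonical metrics. For an abelian subvariety $B$ put $\deg_LB=(L^{\dim B}\cdot B)$ and $\chi(B)=\deg_LB/(\dim B)!$. Abelian subvarieties are always taken over $\Qbar$. If $\Sigma$ is a set of points, $\Sigma(r)$ is the set of sums of $r$ elements of $\Sigma$.

We need two known results. The first is Philippon's zero estimate \cite{Phi}, in the form given by Nakamaye.

\begin{thm}[\cite{Nak}]\label{thm:zero}
Let $\Sigma\subset A(\Qbar)$ be a finite set containing $0$, and let $T\geq0$ be an integer. Suppose that a nonzero section of $L$ vanishes to order greater than $rT$ at every point of $\Sigma(r)$. Then there is an abelian subvariety $B$ of codimension $k\geq1$ with
\[
\binom{T+k}{k}\cdot\#\bigl((\Sigma+B)/B\bigr)\cdot\deg_LB\leq\deg_LA.
\]
\end{thm}

The second is the arithmetic Hilbert--Samuel formula for the canonical metrics, whose top arithmetic self-intersection is zero.

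\begin{thm}[Zhang \cite{Zh}]\label{thm:HS}
Let $\Gamma_n\subset H^0(A,L^n)$ be the lattice of sections of supremum norm at most $1$ at all finite places. Consider the body in $\Gamma_n\otimes_{\Z}\R$ on which all the archimedean supremum norms are at most $1$. Its volume, divided by the covolume of $\Gamma_n$, is $\exp(o(n^{r+1}))$ as $n\to\infty$.
\end{thm}

The following proposition is the analytic part of the paper. Extrapolation at finite places goes back, on abelian varieties, to work such as \cite{DH} and \cite{Gal}. The choice of an extremal subvariety follows Philippon and Waldschmidt \cite{PW}.

\begin{prop}\label{prop:key}
Let $\Sigma\subset A(K)$ be a finite set containing $0$. Let $M\geq1$, $S\geq2$ and $0<\omega\leq1$. Assume the following.
\begin{enumerate}
\item[(a)] $\Lie A$ has a $K$-basis which lies in the Lie algebra of the N\'eron model, and whose members have norm at most $M$ for the Riemann form of $L$ at every archimedean place.
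\item[(b)] $\#((\Sigma+B)/B)\geq S^{\codim B}$ for every abelian subvariety $B$.
\item[(c)] There are $w_v\in[0,1]$ with $\sum_{v\mid\ell}n_vw_v=\omega$ and $\nu_v(P)\geq w_v$ for all $P\in\Sigma$ and $v\mid\ell$.
\item[(d)] $\omega S\geq200\,r^2\log(rMS)$.
\end{enumerate}
Then some $P\in\Sigma$ has $\h_L(P)\geq\omega/(20r)$.
\end{prop}

\begin{proof}
The hypotheses persist when $K$ is enlarged.

\emph{Passage to a quotient.} Choose $B_0\neq A$ for which
\[
\rho=\bigl(\chi(A)/\chi(B_0)\bigr)^{1/\codim B_0}
\]
is maximal. Comparison with the zero subvariety gives $\rho\geq1$. Let $\pi:A\to A'=A/B_0$ be the projection. Let $L'$ be the symmetric ample $\Q$-line bundle on $A'$ whose pullback agrees with $L$ on the orthogonal complement of $B_0$. Its Riemann form is the quotient form. Thus $\pi$ increases neither heights nor norms of tangent vectors, and $\chi(\pi^{-1}B')=\chi(B_0)\chi(B')$ for $B'\subset A'$.

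Conditions (a)--(d) therefore pass to $(A',L',\pi\Sigma)$, and it suffices to prove the conclusion there. So we may assume that $L$ is a $\Q$-line bundle with
\begin{equation}\label{eq:ss}
\chi(A)=\rho^r,\qquad \chi(A)/\chi(B)\leq\rho^{\codim B}\ \text{ for all }B,\qquad\rho\geq1.
\end{equation}
Let $n$ tend to infinity through sufficiently divisible integers, and put
\[
h_n=\dim H^0(A,L^n)=(n\rho)^r,\qquad U=\lfloor rn\rho/6\rfloor,\qquad T=\lfloor r^2n\rho/S\rfloor+1.
\]

\emph{The auxiliary section.} At $v\mid\ell$, a section $s\in\Gamma_n$ has an expansion $\sum a_\kappa z^\kappa$ on the formal group, with integral coefficients. For each $v$ with $w_v>0$ we require that $v(a_\kappa)\geq w_vU$ whenever $|\kappa|<U$. The number of these multi-indices is $(1+o(1))U^r/r!$. Since $U^r/r!\leq(e/6)^rh_n$, it is less than $h_n/2$ for large $n$. The conditions thus define a subgroup of $\Gamma_n$ of index at most
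\[
\ell^{[K:\Q]\,h_n(\omega U+1)/2}.
\]
By Theorem \ref{thm:HS} and Minkowski's theorem, this subgroup contains $s\neq0$ with
\[
\log\|s\|_{\sup,v}\leq\tfrac12\omega U\log\ell+o(n)\qquad(v\mid\infty).
\]
If $w_v>0$, then $\|s\|_v\leq\ell^{-w_vU}$ on the polydisc $\max_i|z_i|_v\leq\ell^{-w_v}$.

\emph{A nonzero Taylor coefficient.} Suppose that $s$ vanishes to order greater than $rT$ on $\Sigma(r)$. Theorem \ref{thm:zero}, together with (b) and \eqref{eq:ss}, gives $(TS)^k/k!\leq(rn\rho)^k$ for some $1\leq k\leq r$. Then $TS\leq r^2n\rho$, contrary to the choice of $T$.

So $s$ has exact order $m\leq rT$ at some $P\in\Sigma(r)$. Its leading term at $P$ is a form of degree $m$ on $\Lie A$ with values in the fiber $L^n_P$. Write this form in the basis of (a), and let $\beta\in L^n_P$ be a nonzero coefficient. Then
\begin{equation}\label{eq:product}
\sum_vn_v\log\|\beta\|_v=-n\,\h_L(P).
\end{equation}

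\emph{Local estimates.} Let $v$ be finite. A rigidified line bundle on $A$ has a unique rigidified extension to the identity component of the N\'eron model, and this extension induces the canonical metric on its integral points. Apply this to $t_P^*L^n\otimes(L^n_P)^{-1}$, where $t_P$ is translation by $P$. It follows that $t_P^*L^n$ has a frame of constant norm on the open unit polydisc given by the formal group. The basis in (a) is integral, so Cauchy's inequality gives $\|\beta\|_v\leq1$.

If $v\mid\ell$ and $w_v>0$, the polydisc of radius $\ell^{-w_v}$ is a subgroup containing $P$, by (c). Cauchy's inequality on this polydisc gives
\[
\|\beta\|_v\leq\ell^{-w_v(U-m)}.
\]

If $v$ is archimedean, we have $\|s(P+\exp z)\|_v=|\vartheta(z)|\exp(-\pi n\|z\|^2/2)$ for an entire function $\vartheta$. Use coordinates in the basis of (a), and apply Cauchy's inequality on the polydisc of radius $(rM\sqrt S)^{-1}$. On it $\|z\|^2\leq1/S$. Since $n/S\leq T$, we obtain
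\begin{align*}
\log\|\beta\|_v&\leq\log\|s\|_{\sup,v}+\frac{\pi n}{2S}+m\log(rM\sqrt S)\\
&\leq\tfrac12\omega U\log\ell+4rT\log(rMS)+o(n).
\end{align*}

Insert these estimates in \eqref{eq:product}, divide by $n$, and let $n\to\infty$. The result is
\[
\max_{P\in\Sigma(r)}\h_L(P)\geq r\rho\left(\Bigl(\frac1{12}-\frac{r^2}S\Bigr)\omega\log\ell-\frac{4r^2\log(rMS)}S\right).
\]
By (d), the right side is at least $r\omega(\frac1{12}-\frac1{100}-\frac1{50})\geq r\omega/20$. The left side is at most $r^2\max_{P\in\Sigma}\h_L(P)$.
\end{proof}

\section{The Hecke module generated by a point}\label{sec:hecke}

We return to $J$, and write $\|x\|=\h(x)^{1/2}$. We first recall some standard facts, for which see \cite{DI}.

For $X_1(N)$ we use the model classifying embeddings $\mu_N\hookrightarrow E$. The other usual model becomes isomorphic to it over $\Q(\mu_N)$, so this choice does not affect Theorem \ref{thm:main}. The degree $d_N$ of $X\to X(1)$ satisfies $N\ll d_N$ and $g\ll d_N\ll g$, by the genus formula.

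Let $\T$ be the $\Q$-algebra generated by all the Hecke operators $T_n$. They act on $J$ covariantly, are defined over $\Q$, and induce the usual operators on cusp forms of weight $2$. Let $\partial\in\Lie J$ be the functional $f\mapsto a_1(f)$ on cusp forms. The pairing $(t,f)\mapsto a_1(tf)$ is perfect, so $\Lie J$ is free over $\T$ with basis $\partial$. A nonzero differential cannot vanish to order $2g-1$ at $\infty$, so the $T_n$ with $n<2g$ span $\T$.

Pushforward and pullback along a map of curves of degree $d$ have norm at most $\sqrt d$, both for $\|\cdot\|$ and for the Riemann form on Lie algebras. Hence $T_n$ has norm at most $\sum_{d\mid n}d$ in both senses, and
\begin{equation}\label{eq:Tn}
\sum_{n<2g}\|T_n\|\ll g^2.
\end{equation}
For a prime $q\nmid N$ the operator $T_q$ is normal, and Weil's bound gives $\|T_q\|\leq2\sqrt q$.

By multiplicity one, each Galois orbit of newforms $f$ of level $N$ gives a direct factor $K_f=e_f\T$ of $\T$, where $e_f$ is an idempotent. This factor is a totally real or CM field. The abelian subvariety $A_f=e_fJ$ has dimension $[K_f:\Q]$, and each embedding of $K_f$ occurs once in $\Lie A_f\otimes\CC$. The Atkin--Lehner involution $w_N$ preserves $A_f$ and acts on $K_f$ by complex conjugation. The sum $\Jnew$ of the $A_f$ is the identity component of the common kernel of the degeneracy maps to lower levels.

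The next three lemmas provide conditions (a) and (b) of Proposition \ref{prop:key}.

\begin{lem}\label{lem:lie}
Let $A$ be a nonzero sum of some of the $A_f$. Then $A$ satisfies condition {\rm(a)} with $\log M\ll g\log 2g$.
\end{lem}

\begin{proof}
The curve $X_1(N)$ has a smooth, though not proper, model over $\Z$ on which the Tate curve gives a $\Z[[q]]$-valued point \cite[\S9.3]{DI}. The Abel--Jacobi map based at $\infty$ extends to this model by the N\'eron mapping property, and it sends $d/dq$ to $\partial$. So $\partial$ is integral for $X_1(N)$, and hence, by pushforward, for $X_0(N)$.

The disc $|q|<e^{-2\pi}$ embeds in $X$. Integrating over it shows that $|a_1(f)|$ is at most a constant times the $L^2$-norm of $f\,dq/q$. Thus $\|\partial\|\ll1$.

Write $A=eJ$, with $e\in\T$ idempotent. The algebra $\T$ has at most $g$ complex characters. We can therefore choose integers $0\leq c_n\leq g^2$ such that $\theta=\sum_{n<2g}c_nT_n$ separates them. By \eqref{eq:Tn}, $\|\theta\|\ll g^4$. Let $\Psi\in\Z[Y]$ be the characteristic polynomial of $\theta$ on $(1-e)\T$, and put $t=\Psi(\theta)$. Then $t$ vanishes on $(1-e)\T$ and is invertible on $e\T$. Moreover $\|t\|\leq(1+2\|\theta\|)^g$.

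Thus $t$ is a surjective homomorphism $J\to A$ over $\Q$. The vectors $tT_n\partial$ with $n<2g$ span $\Lie A$, are integral for the N\'eron model of $A$, and have the required size.
\end{proof}

For a subspace $V\subset J(\Qbar)\otimes\Q$, let $A_V$ be the smallest abelian subvariety with $V\subset A_V(\Qbar)\otimes\Q$. The subvariety produced by the zero estimate need not be stable under $\T$. The following lemma deals with this, by a submodularity argument familiar from proofs of Kneser's addition theorem.

\begin{lem}\label{lem:rank}
Let $V\subset\Jnew(\Qbar)\otimes\Q$ be a $\T$-submodule of finite dimension, and let $B\subset A_V$ be an abelian subvariety. Then the image of $V$ in $(A_V/B)(\Qbar)\otimes\Q$ has dimension at least $\dim A_V-\dim B$.
\end{lem}

\begin{proof}
For a subspace $W\subset V$ put $\psi(W)=\dim A_W-\dim_\Q W$. Since $A_{W+W'}=A_W+A_{W'}$ and $A_{W\cap W'}\subset A_W\cap A_{W'}$, we have
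\[
\psi(W+W')+\psi(W\cap W')\leq\psi(W)+\psi(W').
\]
So a sum of subspaces minimizing $\psi$ again minimizes $\psi$, and there is a largest such subspace $W_0$. The units of $\prod K_f$ act on $\Jnew$ by quasi-isogenies and therefore preserve $\psi$. They span $\prod K_f$, so $W_0$ is a submodule.

Write $V=W_0\oplus V_1\oplus\dots\oplus V_k$ with each $V_i$ simple. Each $V_i$ is a $K_f$-line in $A_f(\Qbar)\otimes\Q$ for some $f$, so $\psi(V_i)\leq0$. Hence $\psi(V)\leq\psi(W_0)\leq\psi(W)$ for every $W$. For $W=V\cap(B(\Qbar)\otimes\Q)$ this gives
\[
\dim V/W\geq\dim A_V-\dim A_W\geq\dim A_V-\dim B.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:closure}
Let $y\in\Jnew(\Qbar)\otimes\Q$ and $V=\T y+\T w_Ny$. Then $A_V$ is the sum of those $A_f$ for which $e_fy\neq0$.
\end{lem}

\begin{proof}
Clearly $A_V$ is contained in this sum. Suppose that $e_fy\neq0$, and put $B=A_{K_fy}$. This is a nonzero $K_f$-stable subvariety of $A_f$, and both $B$ and $w_NB$ lie in $A_V$. Since $H_1(B,\Q)$ is a $K_f$-vector space, each embedding of $K_f$, or else its complex conjugate, occurs in $\Lie B\otimes\CC$. The involution $w_N$ interchanges conjugate eigenlines, so $B+w_NB=A_f$.
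\end{proof}

\begin{prop}\label{prop:close}
Let $\ell\geq3$ be a prime not dividing $N$. Let $y\in J(\Qbar)$ be a nontorsion point with $\nu(y)\geq\omega>0$. Then
\[
\h(y)\gg\frac{\omega^5}{\ell^2g^{11}\log^2(2g/\omega)}.
\]
\end{prop}

\begin{proof}
Suppose first that a nonzero multiple of $y$ lies in $\Jnew$. Let $A=A_V$ be as in Lemma \ref{lem:closure}. The image of $y$ in $J/A$ is a torsion point with $\nu\geq\omega$. By Lemma \ref{lem:torsion} there is a power $\ell^k\leq\ell/\omega$ such that $y'=\ell^ky$ lies in $A$. Put
\[
\Sigma=\Bigl\{\sum_{n<2g}(a_nT_ny'+b_nT_nw_Ny')\ :\ a_n,b_n\in\Z,\ 0\leq a_n,b_n<S\Bigr\},
\]
where $S=\lceil C\omega^{-1}g^3\log(2g/\omega)\rceil$ and $C$ is a large absolute constant.

We check the hypotheses of Proposition \ref{prop:key}. Lemma \ref{lem:lie} gives (a), and then (d) holds by the choice of $S$. By Lemma \ref{lem:rank}, for each $B\subset A$ at least $\codim B$ of the points $T_ny'$, $T_nw_Ny'$ are linearly independent in $A/B$. This gives (b). Every point of $\Sigma$ is the image of $y$ under an endomorphism, so (c) holds in $J$, with $w_v=\omega\nu_v(y)/\nu(y)$.

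Condition (c) is needed in $A$, and the inclusion $A\subset J$ may fail to extend to a closed immersion in general. Here $A$ is defined over $\Q$, both varieties have good reduction at $\ell$, and the ramification index $1$ of $\Z_\ell$ is less than $\ell-1$. So the inclusion does extend to a closed immersion of abelian schemes over $\Z_\ell$, by \cite[\S7.5, Thm.~4]{BLR}. Hence $\nu_v$ is the same whether computed in $A$ or in $J$.

Proposition \ref{prop:key} and \eqref{eq:Tn} now give
\[
\frac{\omega}{20g}\leq\max_{P\in\Sigma}\h(P)\ll\Bigl(Sg^2\,\frac\ell\omega\Bigr)^2\h(y),
\]
which is the required bound.

In general, let $N'$ be the smallest divisor of $N$ such that some degeneracy map to level $N'$ sends $y$ to a nontorsion point $y_1$. We allow $N'=N$ and the identity map. Let $g'$ be the genus at level $N'$. Composites of degeneracy maps are degeneracy maps, so a nonzero multiple of $y_1$ is new. Moreover $\nu(y_1)\geq\omega$, and
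\[
\h(y_1)\leq(d_N/d_{N'})\,\h(y)\ll(g/g')\,\h(y).
\]
The bound for $y_1$ therefore implies the bound for $y$.
\end{proof}

\section{Reduction modulo $\ell$ over $\Qab$}\label{sec:red}

Let $\ell$ and $q$ be the two smallest primes $\geq7$ which do not divide $N$. Then $\ell,q\ll\log N$. On the reduction of $J$ modulo $\ell$, the Frobenius endomorphism $F$ satisfies the Eichler--Shimura relation
\begin{equation}\label{eq:ES}
\langle\ell\rangle F^2-T_\ell F+\ell=0
\end{equation}
(see \cite[\S3]{Gr}), and similarly modulo $q$. The diamond operator $\langle\ell\rangle$ is an isometry, and it is trivial for $X_0(N)$. Since $1+2\sqrt\ell<\ell$, any three points $x_0,x_1,x_2$ of the same positive height satisfy
\begin{equation}\label{eq:nonzero}
0<\|\langle\ell\rangle x_2-T_\ell x_1+\ell x_0\|\leq2\ell\,\|x_0\|.
\end{equation}
The same holds for $q$.

We shall use a Frobenius element when there is little ramification at $\ell$, and an inertia element otherwise. This alternative is due to Amoroso and Dvornicich \cite{AD}. It was applied to relative degrees by Amoroso and Zannier \cite{AZ}, and to abelian varieties in \cite{BS}. An inertia element may move a point only by torsion, and our first task is to avoid this at a cost which is uniform in $N$.

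Put $G=\Gal(\Qbar/\Q)$ and $H=\Gal(\Qbar/\Qab)$, so that $\delta(x)=\#Hx$. The group $G/H=\widehat{\Z}^\times$ permutes the $H$-orbits. For $n\geq1$ let $U_n=1+\ell^n\Z_\ell$, regarded as a subgroup of $G/H$. Write $\bar x$ for the image of $x$ in $J(\Qbar)\otimes\Q$. Let $n(x)$ be the least $n\geq1$ such that $U_n$ stabilizes $Hx$, and let $\bar n(x)$ be the least $n\geq1$ such that $U_n$ stabilizes $H\bar x$. Clearly $\bar n(x)\leq n(x)$.

\begin{lem}\label{lem:descent}
Let $x\in J(\Qbar)$ be nontorsion, and put $\delta=\delta(x)$. There is a nontorsion point $x'$ such that
\[
\delta(x')\leq\delta^3,\qquad\|x'\|\leq2q\delta\,\|x\|,\qquad\ell^{\,n(x')-\bar n(x')}\leq\delta(x').
\]
\end{lem}

\begin{proof}
Let $G_0$ be the normal subgroup of $G$ fixing all the conjugates of $\bar x$. Let $x_0$ be the sum of the points in the orbit of $x$ under $H\cap G_0$. Then $H\cap G_0$ fixes $x_0$, we have $\delta(x_0)\leq\delta$, and $\bar x_0=m\bar x$ with $1\leq m\leq\delta$.

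Choose a Frobenius element $\sigma\in G$ at $q$, and put
\[
\Phi=\langle q\rangle\sigma^2-T_q\sigma+q,\qquad x'=\Phi x_0.
\]
By \eqref{eq:nonzero}, the operator $\Phi$ is injective on $J(\Qbar)\otimes\Q$, and $0<\|x'\|\leq2q\delta\|x\|$. The bound $\delta(x')\leq\delta^3$ is clear. Let $W$ be the $\T$-module generated by the conjugates of $\bar x'$. It has finite dimension and is stable under $\Phi$, so $\Phi W=W$. Since $\Phi$ is injective and $\Phi\bar x_0\in W$, we have $\bar x_0\in W$.

Choose $\tau$ in a wild inertia group at $\ell$ whose image topologically generates $U_1$. Put $\bar n=\bar n(x')$, and let $\ell^k$ be the largest power of $\ell$ not exceeding $\delta(x')$. As $G/H$ is abelian, $\tau^{\ell^{\bar n-1}}$ stabilizes the $H$-orbit of every conjugate of $\bar x'$. Its cycles on these orbits have $\ell$-power length at most $\delta(x')$. Therefore
\[
\gamma=\tau^{\ell^{\bar n-1+k}}
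\]
acts trivially on $W$, and so $\gamma\in G_0$.

The point $\gamma x_0-x_0$ is torsion, and it reduces to zero at a place above $\ell$. Its order is thus a power of $\ell$, and $\Phi$ kills it by the Eichler--Shimura relation at $q$. The commutators of $\gamma$ with powers of $\sigma$ lie in $H\cap G_0$, so they fix $x_0$. Hence
\[
\gamma x'-x'=\Phi(\gamma x_0-x_0)=0.
\]
The image of $\gamma$ topologically generates $U_{\bar n+k}$, so $n(x')\leq\bar n+k$.
\end{proof}

In the next lemma, points of $\PP^s(\Qbar_\ell)$ are given by integral coordinates, one of which is a unit. A congruence modulo $\ell^w$ means that the difference has valuation at least $w$.

\begin{lem}\label{lem:chow}
Let $z_1,\dots,z_D$ and $z'_1,\dots,z'_D$ be points of $\PP^s(\Qbar_\ell)$. Suppose that the Chow forms $\prod_i(u\cdot z_i)$ and $\prod_i(u\cdot z'_i)$, as polynomials in $u=(u_0,\dots,u_s)$, are congruent modulo $\ell^w$ up to a unit. Then each $z_i$ is congruent modulo $\ell^{w/D}$, as a point of $\PP^s$, to some $z'_j$.
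\end{lem}

\begin{proof}
After an integral change of coordinates, $z_i=(1,0,\dots,0)$. On setting $u_0=0$ the first product vanishes, so the second is divisible by $\ell^w$. By Gauss's lemma one of its factors is then divisible by $\ell^{w/D}$.
\end{proof}

\begin{prop}\label{prop:move}
Let $x$ be a nontorsion point with $\delta(x)=D$ and $\ell^{\,n(x)-\bar n(x)}\leq D$. There is a nontorsion point $y$ such that
\[
\|y\|\leq2\ell\,\|x\|,\qquad\nu(y)\geq\frac1{\ell D^4}.
\]
\end{prop}

\begin{proof}
Embed the abelian scheme over $\Z_{(\ell)}$ which extends $J$ in some $\PP^s$. Put $n=n(x)$, $\bar n=\bar n(x)$ and $Z=Hx$. The set $Z$ is defined over $\Q(\zeta)$, where $\zeta$ is a root of unity of order $\ell^nm$ with $\ell\nmid m$. The ring $R=\Z_{(\ell)}[\zeta]$ is principal. So we may scale the Chow form of $Z$ to have coefficients in $R$ which generate the unit ideal. We work over a number field containing $\zeta$ and all the conjugates of $x$.

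Suppose that $\bar n\geq2$. Choose $\tau\in U_{\bar n-1}$ which does not stabilize $H\bar x$. The order of $\tau(\zeta)/\zeta$ divides $\ell^{n-\bar n+1}\leq\ell D$. Hence
\[
v(\tau a-a)\geq\frac1{\ell D}\qquad(a\in R,\ v\mid\ell).
\]
By Lemma \ref{lem:chow}, for each $v\mid\ell$ there is $x_1\in\tau Z$ with $\nu_v(x-x_1)\geq1/(\ell D^2)$. There are $D$ choices for $x_1$, so one of them satisfies $\nu(x-x_1)\geq1/(\ell D^3)$. The point $y=x-x_1$ is nontorsion, because $\bar x\notin\tau H\bar x$, and $\|y\|\leq2\|x\|$.

Suppose now that $\bar n=1$. The ramification index of $\ell$ in $\Q(\zeta)$ is then at most $\ell^n\leq\ell D$. Choose $\sigma\in G/H$ which raises the $m$-th roots of unity to the $\ell$-th power. We have
\[
v(\sigma a-a^\ell)\geq\frac1{\ell D}\qquad(a\in R,\ v\mid\ell).
\]
The endomorphism $F$ raises projective coordinates to the $\ell$-th power. Modulo $\ell$, this raises the coefficients of a Chow form to the $\ell$-th power. Apply Lemma \ref{lem:chow} first to $Z$ and then to $\sigma Z$. For each $v\mid\ell$ we find $x_1\in\sigma Z$ and $x_2\in\sigma^2Z$ with
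\[
Fx\equiv x_1,\qquad Fx_1\equiv x_2\pmod{\ell^{1/(\ell D^2)}}.
\]
By \eqref{eq:ES}, the point $y=\langle\ell\rangle x_2-T_\ell x_1+\ell x$ has $\nu_v(y)\geq1/(\ell D^2)$. There are $D^2$ choices for $(x_1,x_2)$, so one of them gives $\nu(y)\geq1/(\ell D^4)$. By \eqref{eq:nonzero}, $y$ is nontorsion and $\|y\|\leq2\ell\|x\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\delta=\delta(x)$. Apply Lemma \ref{lem:descent} to $x$, and then Proposition \ref{prop:move} to $x'$. We obtain a nontorsion point $y$ with
\[
\|y\|\leq4\ell q\delta\,\|x\|,\qquad\nu(y)\geq\ell^{-1}\delta^{-12}.
\]
Proposition \ref{prop:close} gives
\[
\h(x)\gg\frac1{\ell^9q^2g^{11}\delta^{62}\log^2(2g\ell\delta)}.
\]
Since $\ell,q\ll\log N\ll\log2g$, the right side is $\gg g^{-12}\delta^{-63}$.
\end{proof}

\section{Heegner points on $X_0^*(p)$}\label{sec:heegner}

Let $p$ be a prime and $J=J_0(p)$. The space $J(\Q)\otimes\R$ is the orthogonal sum of its $f$-components, where $f$ runs through the newforms of level $p$. We write $x^f$ for the $f$-component of $x$.

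We recall the theorem of Gross, Kohnen and Zagier \cite{GKZ}, in the form valid for all discriminants given in \cite[\S7]{BY}. Let $h\in\Z/2p\Z$, and let $m>0$ satisfy $m\equiv-h^2/4p\pmod1$. To this pair is attached a Heegner divisor of discriminant $-4pm$, which is rational over $\Q$ and invariant under $w_p$. Multiply it by $6$ to clear denominators, and subtract the appropriate multiple of $\infty$. This gives a point $y_{m,h}\in J(\Q)$; these are the points meant in Corollary \ref{cor:heegner}.

If $L(f,s)$ has even functional equation, then $y_{m,h}^f=0$. If it has odd functional equation, there is a nonzero vector-valued cusp form
\[
\varphi_f=\Bigl(\sum_mc_f(m,h)q^m\Bigr)_{h\in\Z/2p\Z}
\]
of weight $3/2$ for a unitary representation of the metaplectic cover of $\mathrm{SL}_2(\Z)$, and a vector $z_f\in J(\Q)\otimes\R$, such that
\begin{equation}\label{eq:GKZ}
y_{m,h}^f=c_f(m,h)\,z_f,\qquad\h(z_f)=\kappa\sqrt p\,\frac{L'(f,1)}{\|\varphi_f\|^2}.
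\end{equation}
Here $\kappa>0$ is an absolute constant and $\|\varphi_f\|$ is the Petersson norm.

\begin{lem}\label{lem:heegner}
There is an integral linear combination $y$ of the $y_{m,h}$ such that
\[
0<\h(y^f)\ll p^{9/2}L'(f,1)\qquad\text{for all }f\in\mathcal F_p.
\]
\end{lem}

\begin{proof}
For each $f\in\mathcal F_p$, some $c_f(m,h)$ with $m\leq1/8$ is nonzero. Otherwise the pointwise norm of $\varphi_f/\eta^3$, where $\eta$ is Dedekind's function, would be an $\mathrm{SL}_2(\Z)$-invariant subharmonic function tending to zero at the cusp. It would then vanish identically.

There are at most $2p$ pairs $(m,h)$ with $m\leq1/8$. For these, integration over the part of the fundamental domain with imaginary part at least $1$ gives $|c_f(m,h)|\ll\|\varphi_f\|$. Take $y$ to be a combination of the corresponding $y_{m,h}$ with coefficients in $\{0,\dots,g\}$, chosen off the at most $g$ hyperplanes $y^f=0$. The upper bound follows from \eqref{eq:GKZ}, since $g\leq p$.
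\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:heegner}]
Put $k=\#\mathcal F_p$; we may assume $k\geq1$. Let $y$ be as in Lemma \ref{lem:heegner}, and let $\Lambda$ be the lattice generated by the $T_ny$ modulo torsion. The vectors $y^f$ with $f\in\mathcal F_p$ form an orthogonal basis of $\Lambda\otimes\R$. By \eqref{eq:GKZ}, this space contains all the Heegner divisors and their Hecke translates.

Choose $k$ independent vectors among the $T_ny=\sum_fa_n(f)y^f$ with $n<2g$. For these $n$ we have $|a_n(f)|\ll p$. Hadamard's inequality gives
\begin{equation}\label{eq:upper}
\operatorname{covol}(\Lambda)^{2/k}\ll kp^2\Bigl(\prod_f\h(y^f)\Bigr)^{1/k}\ll p^{15/2}\Bigl(\prod_fL'(f,1)\Bigr)^{1/k}.
\end{equation}
Let $\Lambda'$ be the saturation of $\Lambda$ in $J(\Q)/\mathrm{torsion}$. By Theorem \ref{thm:main}, every nonzero vector of $\Lambda'$ has height $\gg p^{-12}$. Minkowski's theorem then gives
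\begin{equation}\label{eq:lower}
\operatorname{covol}(\Lambda')^{2/k}\gg k^{-1}p^{-12}\geq p^{-13}.
\end{equation}
Dividing \eqref{eq:upper} by \eqref{eq:lower}, we find
\[
1\leq[\Lambda':\Lambda]^{2/k}\ll p^{21}\Bigl(\prod_{f\in\mathcal F_p}L'(f,1)\Bigr)^{1/k}.
\]
This proves the first assertion. The second follows because $L'(f,1)\ll p$ by the convexity bound, and $k\leq p$.
\end{proof}

\end{document}
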